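\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Homogenization for Motion by Curvature in Incompressible Flows]
{Homogenization for Motion by Curvature in Periodic and Random Incompressible Flows of Arbitrary Intensity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove almost sure homogenization, in the parabolic scaling, for planar interfaces that move by curvature in a steady periodic or random incompressible flow. The flow may be arbitrarily strong if its law is invariant under a quarter turn. The interface is never pinned, and the limit is an anisotropic, possibly crystalline, curvature flow whose deterministic Wulff shape has perimeter exactly $2\pi$. For isotropic flows the limit is the curve shortening flow, with unchanged coefficient. Without symmetry, homogenization holds up to a critical intensity, which can be finite only if the Wulff shape collapses to a segment. The proof uses a continuation in the intensity, in which the stationary curves of one flow act as one-way barriers for those of the next.
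\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{S1}

We determine the large-scale motion of a planar interface that is shortened by its curvature and stirred by a random incompressible flow. In level set form, the model is
\begin{equation}\label{1.1}
u_t+v(x,\omega)\cdot\nabla u=|\nabla u|\Div\frac{\nabla u}{|\nabla u|},
\qquad v=\nabla^\perp\psi:=(-\psi_{x_2},\psi_{x_1}),
\end{equation}
where $\omega$ belongs to a probability space $(\Omega,\mathcal F,\bbP)$. This is the curvature G-equation of turbulent combustion \cite{Pet,XYR} with zero laminar flame speed. It also arises as the sharp interface limit of balanced bistable reaction-advection-diffusion equations \cite{BSS}.

Homogenization of fronts has mostly been studied in the ballistic scaling. For the G-equation $u_t+v\cdot\nabla u=c|\nabla u|$ with $c>0$, it was proved for steady ergodic flows by Cardaliaguet and Souganidis \cite{CS}, and for unsteady flows with finite temporal range of dependence by Burago, Ivanov, and Novikov \cite{BIN}. Zhang and Zlato\v s \cite{ZZ} extended the latter result to temporally mixing media and to KPP reaction-diffusion equations, and described the limit by a deterministic Wulff shape. Ballistic limits in the presence of curvature were obtained for cellular flows in \cite{GLXY}, and for forced mean curvature flow in \cite{LS,CM,AC,FI}. In all these works a driving force moves the front, and the limit is a first-order equation.

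Without a driving force, the interface moves on the parabolic time scale. The function $u^\eps(t,x,\omega):=u(\eps^{-2}t,\eps^{-1}x,\omega)$ solves
\begin{equation}\label{1.2}
u^\eps_t+\eps^{-1}v(\eps^{-1}x,\omega)\cdot\nabla u^\eps=|\nabla u^\eps|\Div\frac{\nabla u^\eps}{|\nabla u^\eps|}.
\end{equation}
The medium is now a term of size $\eps^{-1}$, and the limit should again be a second-order geometric equation. Much less is known about problems of this type, even in periodic media. Barles, Cesaroni, and Novaga \cite{BCN} treated graphs in laminar media, and Morfe \cite{Mor} treated periodic mobilities. Oscillating forcings of size $O(1)$ were studied in \cite{CNV}, and for the square crystalline curvature in \cite{BMN,MN}. Feldman and Morfe \cite{FM} showed that a periodic medium can pin interfaces on this scale, so that the limit does not move at all. We know of no earlier result in which curvature flow with a forcing of size $\eps^{-1}$, in a static non-laminar periodic or random medium, is shown to converge to a curvature flow.

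We obtain such a result for \eqref{1.2}, for flows of any intensity. Our hypotheses on the medium are spatial analogs of those in \cite{ZZ}.

\begin{definition}\label{D.1.1}
A bounded measurable $\psi:\R^2\times\Omega\to\R$ is a {\it mixing stream function} if the following hold. Each $\psi(\cdot,\omega)$ is smooth with bounded derivatives of all orders, the law of $\psi$ is invariant under translations by $\Z^2$, and $\lim_{s\to\infty}s^a\phi_\psi(s)=0$ for some $a>0$. Here $\phi_\psi(s)$ is the supremum of $|\bbP[F|E]-\bbP[F]|$ over all events $E,F$ with $\bbP[E]>0$ that are determined by the restrictions of $\psi$ to two closed half-planes at distance at least $s$. We let $\osc\psi:=\sup_{\R^2\times\Omega}\psi-\inf_{\R^2\times\Omega}\psi$.
\end{definition}

The condition on $\phi_\psi$ holds when $\psi$ has a finite range of dependence, and in particular when it is a deterministic periodic function.

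The limit will again be described by a Wulff shape, but this shape now encodes a surface tension instead of a spreading speed. Let $W=-W\subseteq\R^2$ be compact and convex with non-empty interior, and let $\Phi_W(p):=\max_{w\in W}p\cdot w$. The associated curvature flow is
\begin{equation}\label{1.3}
\bar u_t=|\nabla\bar u|\Div\big(\nabla\Phi_W(\nabla\bar u)\big).
\end{equation}
If $\partial W$ is smooth with positive curvature, we understand \eqref{1.3} in the viscosity sense. In general it is a crystalline flow, and we use the unique level set solution of Chambolle, Morini, Novaga, and Ponsiglione \cite{CMNP}. It agrees with the viscosity solution in the smooth case, and it is continuous in $W$ with respect to locally uniform convergence \cite{CMNP}.

\begin{definition}\label{D.1.2}
We say that $\psi$ {\it homogenizes with Wulff shape $W$} if the following holds for almost all $\omega\in\Omega$. Whenever $u_0\in C(\R^2)$ is constant outside a compact set, and $u^\eps$ and $\bar u$ solve \eqref{1.2} and \eqref{1.3} with initial datum $u_0$, we have
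\[
\lim_{\eps\to0}u^\eps(\cdot,\cdot,\omega)=\bar u\qquad\text{uniformly on $[0,T]\times\R^2$, for each $T>0$.}
\]
\end{definition}

\begin{theorem}\label{T.1.3}
Let $\psi$ be a mixing stream function.

(i) If the law of $\psi$ is invariant under the rotation by $\frac\pi2$, then $\psi$ homogenizes with a deterministic Wulff shape $W$, which has $C^1$ boundary and perimeter $2\pi$. If the law is invariant under all rotations, then $W$ is the unit disc, so \eqref{1.3} is
\[
\bar u_t=|\nabla\bar u|\Div\frac{\nabla\bar u}{|\nabla\bar u|}.
\]

(ii) For any non-constant $\psi$ there is $\lambda_*\in[\pi/\osc\psi,\infty]$ such that for each $\lambda\in[0,\lambda_*)$, the function $\lambda\psi$ homogenizes with a deterministic Wulff shape $W_\lambda$ that has $C^1$ boundary and perimeter $2\pi$. If $\lambda_*<\infty$, then the longest segment in $\partial W_\lambda$ has length at least $\pi-(\lambda_*-\lambda)\osc\psi$. In particular, $W_\lambda$ collapses to a segment as $\lambda\to\lambda_*$.
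\end{theorem}

{\it Remarks.}
1. Part (i) has no smallness hypothesis. It applies for every $\lambda$ to the cellular flow $\psi=\lambda\cos(2\pi x_1)\cos(2\pi x_2)$, and to arrays of eddies $\psi=\lambda\sum_{k\in\Z^2}\xi_k\chi(x-k)$ with bounded i.i.d.\ $\xi_k$ and radial $\chi\in C_c^\infty(\R^2)$. Centering the eddies at the points of a Mat\'ern hard-core process gives isotropic examples.
\smallskip

2. The shape $W$ is explicit. For each $J\in\R$, the orbits of the unit vector field $e^{i(J-\psi)}$ have a deterministic asymptotic direction $e^{i\alpha(J)}$, and $\partial W$ is the curve with arclength parameter $J$ and tangent $e^{i\alpha(J)}$.
\smallskip

3. The coefficient in front of the curvature in \eqref{1.3} is the radius of curvature of $\partial W$. Perimeter $2\pi$ means that its average over directions is $1$, its value in the absence of flow. So stirring only redistributes this coefficient among directions. Averaged G-equations in combustion modeling add an eddy diffusivity to it \cite{Pet}, but no such term appears in the present setting.
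\smallskip

4. Crystalline limits do occur. Let $c_k:=\cos(2\pi x_k)$ and $\psi=\lambda c_1c_2(c_1+c_2)$ with $\lambda\ne0$. On the line $x_2=\frac14$ we have $\psi=0$ and $\psi_{x_2}=-2\pi\lambda c_1^2$. This line is therefore a hyperbolic periodic orbit of $e^{-i\psi}$ on the torus, and it persists for all small $|J|$. Hence $\alpha$ is constant near $0$, and $\partial W$ contains a segment.
\smallskip

5. Some hypothesis such as the symmetry in (i) is needed for strong flows. In the shear flow $\psi=\lambda\sin(2\pi x_1)$, a horizontal line evolves as the graph of a solution to $f_t=(\arctan f_{x_1}+\psi)_{x_1}$. Hence $\frac d{dt}\int_{-1/4}^{1/4}f\,dx_1\ge2\lambda-\pi$, while the mean of $f$ is constant. So once $\lambda$ exceeds the value $\frac\pi2$ given by (ii), a flat interface grows fingers whose length in the variables of \eqref{1.2} is of order $t/\eps$.
\smallskip

6. Our flows are steady and planar, and the laminar speed is zero. We do not treat the time-dependent flows of \cite{BIN,ZZ}.
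\medskip

The proof is organized around the {\it phase} $j=\theta+\psi$ of a curve, where $\theta$ is its tangent angle. The normal velocity in \eqref{1.1} is the arclength derivative of $j$. Curves of constant phase are therefore stationary, and they are the orbits in Remark 2. These are smooth versions of the flow lines of imaginary geometry \cite{MS}, and as there, curves with different phases can cross in only one sense.

The first difficulty is that for strong flows these orbits turn by arbitrarily large angles, so they have no evident direction of travel. (For merely ergodic planar vector fields, asymptotic directions need not exist \cite{BL}.) We increase the intensity in steps of a fixed size. The orbits of one flow confine those of the next flow to a cone, and inside a cone mixing yields a law of large numbers. The latter step restarts orbits with a safety margin, in the spirit of \cite{BIN,ZZ}.

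The second difficulty is that $\alpha$ is only known to be continuous and monotone, so we have neither correctors nor smooth solutions of \eqref{1.3} to perturb. Instead we compare two different media with the same $\alpha$ directly. For short times we use a doubling of variables in the style of Kru\v zkov \cite{Kru}, and we then globalize by Ilmanen's interposition argument \cite{Ilm}, in the form given in \cite{HW}.
\smallskip

{\bf Organization of the Paper.}
Section \ref{S2} introduces the phase and lists the results that we use from the literature. Section \ref{S3} constructs $\alpha$. Section \ref{S4} contains the short-time comparison, and Section \ref{S5} completes the proof of Theorem \ref{T.1.3}.

\section{The Phase of a Curve}\label{S2}

We identify $\R^2$ with $\mathbb C$, and write $a\times b:=\operatorname{Im}(\bar ab)$, $\R_+:=[0,\infty)$, and $B_R:=B_R(0)$. Closed embedded curves are oriented counterclockwise. We denote by $s$ the arclength, by $\theta$ a continuous tangent angle, and by $V$ the velocity in the direction of the left normal $ie^{i\theta}$.

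A {\it medium} is a pair $(g,\psi)$ of smooth functions on $\R$ and $\R^2$, where $g'>0$, $g(\theta+\pi)=g(\theta)+\pi$, and $\psi$ has bounded derivatives of all orders. The {\it phase} of an oriented $C^1$ curve $\gamma$ is $j:=g(\theta)+\psi(\gamma)$, which is defined up to a constant in $2\pi\Z$. We consider the motion
\begin{equation}\label{2.1}
V=\partial_sj=g'(\theta)\theta_s+\nabla\psi\cdot e^{i\theta},
\end{equation}
which does not depend on the orientation. Its level set equation is
\begin{equation}\label{2.2}
u_t+\nabla^\perp\psi\cdot\nabla u=g'\big(\arg(i\nabla u)\big)\,|\nabla u|\Div\frac{\nabla u}{|\nabla u|}.
\end{equation}
Thus \eqref{1.2} corresponds to the medium $({\rm id},\psi(\eps^{-1}\cdot,\omega))$. We will use four known facts.
\smallskip

(A) \cite{Ang,Oak} A smooth embedded closed curve has a unique smooth evolution by \eqref{2.1}. It stays embedded, and it exists for all times or until it shrinks to a point.
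\smallskip

(B) \cite{Ang} Consider two distinct solutions to \eqref{2.1}, each an arc or a closed curve, such that neither meets an endpoint of the other. The number of their intersections is finite for $t>0$ and does not increase, and it drops whenever they are tangent.
\smallskip

(C) \cite{CGG,BSS,Gig} For each $u_0$ as in Definition \ref{D.1.2}, equation \eqref{2.2} has a unique bounded uniformly continuous viscosity solution $u$. Let $U(t)$ be bounded open sets whose boundaries are disjoint smooth closed curves solving \eqref{2.1}. If a set $\{u(t,\cdot)\ge b\}$ or $\{u(t,\cdot)\le b\}$ is contained in $U(t)$, or is disjoint from $\overline{U(t)}$, then this remains true at later times.
\smallskip

(D) \cite{Ilm}, \cite[Appendix]{HW} If $E$ is compact, $F$ is closed, and $d:=\dist(E,F)\in(0,\infty)$, then there is a bounded open set $U\supseteq E$ with $C^1$ boundary such that $U\cap F=\emptyset$ and $\dist(E,\partial U),\dist(F,\partial U)\ge\frac d2$.
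\smallskip

If a closed curve $\Gamma(t)$ solves \eqref{2.1} and bounds $A(t)$, then for continuous $\zeta$ we have
\begin{equation}\label{2.3}
\frac d{dt}\int_{A(t)}\zeta\,dx=-\int_{\Gamma(t)}\zeta\,dj,\qquad\text{and so}\qquad\frac d{dt}|A(t)|=-2\pi.
\end{equation}
Let $\sigma$ be a parameter whose points move in the normal direction. Then $\theta_t=\partial_sV$, so $j_t=aj_{\sigma\sigma}+bj_\sigma$ with some smooth $a>0$ and $b$. The periodic function $w:=j_\sigma$ thus solves $w_t=(aw_\sigma+bw)_\sigma$. It follows that
\begin{equation}\label{2.4}
\text{the total variation $\textstyle\int_{\Gamma(t)}|dj|=\int_{\Gamma(t)}|V|\,ds$ does not increase.}
\end{equation}

A {\it $J$-arc} is an arc with constant phase $J$, that is, a piece of an orbit of the unit vector field $\exp(ig^{-1}(J-\psi))$. It is a stationary solution to \eqref{2.1}, and reversing it gives a $(J+\pi)$-arc. The field has no zeros, so by the Poincar\'e--Bendixson theorem its orbits leave every compact set in both time directions. The properties of $g$ also give the following {\it crossing rule}. If two arcs meet at a point where their phases satisfy $j_2-j_1\in(0,\pi)$ mod $2\pi$, then the second one crosses the first one transversally, from right to left.

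An {\it increment} of an arc $\gamma$ is a vector $\gamma(s')-\gamma(s)$ with $s\le s'$. For a unit vector $e$, we call $\gamma$ {\it $(e,\delta)$-straight} if all its increments lie within distance $\delta$ of the ray $\R_+e$.

\begin{lemma}\label{L.2.1}
Let $0<\delta<R$ and assume that every $J$-arc in $B_{6R}$ is $(e,\delta)$-straight. If an arc $\gamma$ in $B_R$ has its phase in $(J,J+\pi)$, then all its increments $\Delta$ satisfy $e\times\Delta\ge-\delta$.
\end{lemma}

\begin{proof}
Let $z:=\gamma(s)$, and let $Q$ be the open square with center $z$, side length $6R$, and a side parallel to $e$. Then $\gamma\subseteq Q$ and $\overline Q\subseteq B_{6R}$. The maximal $J$-arc through $z$ in $Q$ stays within $\delta$ of the line $z+\R e$, and it crosses $Q$ in the direction $e$. It splits $Q$ into two components, and the one on its left lies in $\{x\,|\,e\times(x-z)\ge-\delta\}$. By the crossing rule, $\gamma$ enters this component at $z$ and cannot leave it afterwards.
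\end{proof}

\section{Asymptotic Directions of Stationary Curves}\label{S3}

In this section $g={\rm id}$. A family of events indexed by $L\ge2$ holds {\it with overwhelming probability} (w.o.p.) if the probabilities of the complements are $O(L^{-k})$ for every $k$. Let $\mathcal A$ be the set of continuous non-decreasing functions $\alpha:\R\to\R$ with $\alpha(J+\pi)=\alpha(J)+\pi$. For $\alpha\in\mathcal A$, let $\ell(\alpha)\in[0,\pi)$ be the maximal length of an interval on which $\alpha$ is constant.

\begin{definition}\label{D.3.1}
A mixing stream function $\psi$ is {\it directed}, with direction function $\alpha\in\mathcal A$, if for each $J$ there is $\beta<1$ such that w.o.p.\ every $J$-arc in $B_L$ is $(e^{i\alpha(J)},L^\beta)$-straight.
\end{definition}

We first show that confinement to a cone improves to confinement to a ray.

\begin{lemma}\label{L.3.2}
Let $\psi$ be a mixing stream function and $I$ an open interval. Assume that there are $m\ge1$, $\beta\in(0,1)$, and orthonormal coordinates $(x,y)$ such that w.o.p.\ all increments of all $J$-arcs in $B_L$ with $J\in I$ satisfy
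\begin{equation}\label{3.1}
\Delta x\ge-L^\beta\qquad\text{and}\qquad|\Delta y|\le m|\Delta x|+L^\beta.
\end{equation}
Then there are $\beta'<1$ and a continuous $e:I\to\mathbb S^1$ such that for each $J\in I$, w.o.p.\ every $J$-arc in $B_L$ is $(e(J),L^{\beta'})$-straight.
\end{lemma}

\begin{proof}
Fix $J\in I$. No constant below depends on $J$. For large $L$ let
\[
r:=(20mL)^\beta,\qquad K:=L^{(1+\beta)/2},\qquad N:=\lceil2L/K\rceil,\qquad D:=20mr,
\]
so that $1\ll r\ll K\ll L$. For a lattice point $q\in\Z^2$, follow the $J$-arc starting at $q$ until it leaves the box $q+(-2r,K+3)\times(-3mK,3mK)$, and let $\xi(q)$ be its total increment in $y$. Then $|\xi(q)|\le3mK$, the variable $\xi(q)$ is determined by $\psi$ on the closed box, and its mean $\mu$ does not depend on $q$.

Given $q=(q_x,q_y)\in\Z^2\cap B_{L+1}$, define a chain by $y_0:=q_y+D$ and
\[
x_k:=q_x+1+k(K+4r),\qquad y_{k+1}:=y_k+\xi(q_k)+D\qquad(0\le k\le N),
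\]
where $q_k$ is a lattice point within distance $1$ of $(x_k-2,y_k)$, chosen by a fixed rule. All the boxes involved lie in $B_{20mL}$. The box of $q_k$ lies in the strip $x_k-3-2r\le x\le x_k+K+2$, and consecutive strips are at least $r$ apart. The point $q_k$ is determined by $\psi$ on the half-plane that ends with the previous strip. Given $\psi$ on that half-plane, the conditional mean of $\xi(q_k)$ is within $6mK\phi_\psi(r)$ of $\mu$. Azuma's inequality and a union bound now show that for any $\kappa>0$, w.o.p.
\begin{equation}\label{3.2}
\Big|\sum_{l<k}\xi(q_l)-k\mu\Big|\le K\sqrt N\,L^\kappa+6mKN\phi_\psi(r)\qquad\text{for all $q$ and all $k\le N$.}
\end{equation}

Assume \eqref{3.2}, and also \eqref{3.1} in $B_{20mL}$, where its error term is $r$. The arc from $q_k$ then leaves its box through the right side. So it contains a crossing $\sigma_k$ of the strip $x_k\le x\le x_k+K$, that is, a sub-arc that joins the left boundary line to the right one through the interior. By \eqref{3.1}, $\sigma_k$ starts at height at least $y_k-5mr$ and ends at height at most $y_k+\xi(q_k)+5mr$.

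Let $\gamma$ be a $J$-arc in $B_L$ whose initial point is within distance $1$ of $q$. We claim that
\begin{equation}\label{3.3}
\text{every point of $\gamma$ with $x=x_k$ has $y\le y_k-10mr$.}
\end{equation}
For $k=0$ this follows from \eqref{3.1}. Assume it for $k$, and let $\gamma$ reach $x=x_{k+1}$. Then $\gamma$ contains a crossing of the above strip, which starts strictly below $\sigma_k$. Both crossings are orbits of the same vector field, so they are disjoint, and the crossing in $\gamma$ also ends below $\sigma_k$. By \eqref{3.1}, the points of $\gamma$ with $x=x_{k+1}$ are at most $5mr$ higher than its endpoint. This proves \eqref{3.3} for $k+1$.

Let $(\Delta x,\Delta y)$ be the total increment of $\gamma$, and let $s_L:=\mu/(K+4r)$. If the final point of $\gamma$ has $x<x_0$, then $|\Delta x|+|\Delta y|\le Cr$. Otherwise it has $x\in[x_k,x_{k+1})$ for some $k\le N$, and \eqref{3.1}--\eqref{3.3} give
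\[
\Delta y-s_L\Delta x\le C\big(K+Nr+K\sqrt N\,L^\kappa+L\phi_\psi(r)\big).
\]
We have $Nr\le CL^{(1+\beta)/2}$, $K\sqrt N\le CL^{(3+\beta)/4}$, and $\phi_\psi(r)\le CL^{-a\beta}$. So for small $\kappa$ the right-hand side is at most $CL^{\beta_1}$ with some $\beta_1\in(\beta,1)$. Chains with $-D$ in place of $D$ give the matching lower bound. Hence w.o.p.\ all increments of $J$-arcs in $B_L$ satisfy
\begin{equation}\label{3.4}
|\Delta y-s_L\Delta x|\le CL^{\beta_1}.
\end{equation}

The $J$-arc from the origin to $\partial B_{L/2}$ has $\Delta x\ge cL$ by \eqref{3.1}. If $L'\in[L,2L]$, then with positive probability it satisfies \eqref{3.4} for both $L$ and $L'$. So $|s_L-s_{L'}|\le CL^{\beta_1-1}$, and $s_L$ converges to some $s_\infty$ at this rate. The claim on straightness follows, with $e(J)$ the direction of $(1,s_\infty)$ and any $\beta'\in(\beta_1,1)$.

Finally, fix a large $L$. Orbits depend continuously on $J$. So if $J'$ is close enough to $J$, then with probability at least $\frac12$ some $J'$-arc in $B_L$ from the origin ends within distance $1$ of the endpoint of the above $J$-arc. With positive probability both arcs are also straight, which gives $|e(J)-e(J')|\le CL^{\beta'-1}$. Thus $e$ is continuous.
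\end{proof}

The next lemma is the continuation step. Its point is that the admissible size of the perturbation depends only on $\ell(\alpha_0)$. It does not depend on the size of $\psi_0$, nor on the scale at which the arcs of $\psi_0$ become straight.

\begin{lemma}\label{L.3.3}
Let $\psi_0,\psi$ be mixing stream functions on the same probability space. If $\psi_0$ is directed with direction function $\alpha_0$, and $\osc(\psi-\psi_0)<\pi-\ell(\alpha_0)$, then $\psi$ is directed.
\end{lemma}

\begin{proof}
Adding a constant to $\psi$ only shifts $J$, so we may assume that $|\psi-\psi_0|\le b$ with $2b<\pi-\ell(\alpha_0)$. Fix $J_0$, and consider the continuous non-decreasing function
\[
b'\mapsto\alpha_0(J_0+b')-\alpha_0(J_0-b').
\]
It equals $\pi$ at $b'=\frac\pi2$. It is less than $\pi$ at $b'=b$, because $\alpha_0$ is not constant on $[J_0+b,J_0-b+\pi]$. So it takes a value in $(0,\pi)$ at some $b'\in(b,\frac\pi2)$. Let $J_\pm:=J_0\pm b'$ and $e_\pm:=e^{i\alpha_0(J_\pm)}$.

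If $|J-J_0|<b'-b$, then a $J$-arc of $\psi$ has its $\psi_0$-phase in $(J_-,J_+)$. This interval lies in both $(J_-,J_-+\pi)$ and $(J_+-\pi,J_+)$. Apply Lemma \ref{L.2.1} to $\psi_0$, once with $J_-$ and once with $J_+-\pi$. We find that w.o.p.\ all increments of all such arcs in $B_L$ satisfy
\[
e_-\times\Delta\ge-CL^\beta\qquad\text{and}\qquad\Delta\times e_+\ge-CL^\beta,
\]
with some $\beta<1$. The angle from $e_-$ to $e_+$ lies in $(0,\pi)$. Taking the $x$-axis along its bisector and increasing $\beta$, we obtain \eqref{3.1}. Since $J_0$ was arbitrary, Lemma \ref{L.3.2} gives a continuous direction $e(J)=e^{i\alpha(J)}$ for all $J\in\R$, and we choose $\alpha$ continuous.

It remains to show that $\alpha\in\mathcal A$. Reversing arcs gives $e(J+\pi)=-e(J)$. If $J<J'<J+\pi$, then Lemma \ref{L.2.1} applied to a long $J'$-arc gives $e(J)\times e(J')\ge0$. By continuity, $\alpha(J')-\alpha(J)\in[0,\pi]$ for all $J'\in[J,J+\pi]$. So $\alpha$ is non-decreasing and $\alpha(J+\pi)=\alpha(J)+\pi$.
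\end{proof}

\begin{theorem}\label{T.3.4}
Let $\psi$ be a non-constant mixing stream function. There is $\lambda_*\in[\pi/\osc\psi,\infty]$ such that $\lambda\psi$ is directed for each $\lambda\in[0,\lambda_*)$, and its direction function $\alpha_\lambda$ satisfies
\begin{equation}\label{3.5}
\ell(\alpha_\lambda)\ge\pi-(\lambda_*-\lambda)\osc\psi.
\end{equation}
If the law of $\psi$ is invariant under the rotation by $\eta\in(0,\pi)$, then $\lambda_*=\infty$ and $\alpha_\lambda(J+\eta)=\alpha_\lambda(J)+\eta$.
\end{theorem}

\begin{proof}
The zero function is directed, with $\alpha_0={\rm id}$. Let $\lambda_*$ be the supremum of all $\lambda$ such that $\lambda'\psi$ is directed for all $\lambda'\in[0,\lambda]$. Lemma \ref{L.3.3} gives $\lambda_*\ge\lambda+(\pi-\ell(\alpha_\lambda))/\osc\psi$, both for $\lambda=0$ and for any $\lambda<\lambda_*$. This is \eqref{3.5}, and for $\lambda=0$ it is the lower bound on $\lambda_*$.

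The rotation by $\eta$ maps $J$-arcs of $\lambda\psi(e^{i\eta}\,\cdot)$ to $(J+\eta)$-arcs of $\lambda\psi$. If it preserves the law, then $\alpha_\lambda(J+\eta)-\alpha_\lambda(J)$ equals $\eta$ mod $2\pi$. This difference also lies in $[0,\pi]$, so it is $\eta$. Hence $\ell(\alpha_\lambda)\le\eta$ for all $\lambda<\lambda_*$, and \eqref{3.5} forces $\lambda_*=\infty$.
\end{proof}

\section{Short-Time Comparison of Two Media}\label{S4}

From now on the arguments are deterministic. We fix $\alpha\in\mathcal A$ and let $e(J):=e^{i\alpha(J)}$. We will often use that
\begin{equation}\label{4.1}
\alpha(J')-\alpha(J)\in(0,\pi)\quad\Longrightarrow\quad J'-J\in(0,\pi).
\end{equation}

\begin{definition}\label{D.4.1}
A sequence of media $(g_n,\psi_n)$ is {\it regular} if for each rational $J$ and all $R,\delta>0$, every $J$-arc in $B_R$ is $(e(J),\delta)$-straight once $n$ is large enough.
\end{definition}

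Subsequences and fixed translates of regular sequences are regular. Fix $\eta_0\in(0,\pi)$ such that $\alpha$ varies by at most $\frac\pi4$ on intervals of length $\eta_0$. For a closed interval $I$ with $|I|\le\eta_0$, let $\mathcal C(I):=\bigcup_{J\in I}\R_+e(J)$.

\begin{lemma}\label{L.4.2}
Given a regular sequence and $R,\delta>0$, the following holds for all large $n$. If an arc in $B_R$ has its phase in a closed interval $I$ with $|I|\le\eta_0$, then its increments lie within $\delta$ of $\mathcal C(I)$. In particular, all $J$-arcs in $B_R$ are $(e(J),\delta)$-straight, for all $J\in\R$ at once.
\end{lemma}

\begin{proof}
Suppose not. After shifting by multiples of $2\pi$ and passing to a subsequence, we have intervals $I_n\to I=[J_1,J_2]$ and increments $\Delta_n\to\Delta\notin\mathcal C(I)$. Lemma \ref{L.2.1} gives $e(J)\times\Delta\ge0$ for all rational $J\in(J_2-\pi,J_1)$, and hence for all $J\in[J_2-\pi,J_1]$. On this interval $\alpha$ takes all values in $[\alpha(J_2)-\pi,\alpha(J_1)]$. The intersection of the corresponding half-planes is $\mathcal C(I)$, a contradiction.
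\end{proof}

\begin{lemma}\label{L.4.3}
Given a regular sequence, let $\Gamma_n\subseteq B_R$ be smooth closed curves whose phases have total variation at most $\Lambda$. Along a subsequence, the curves and their phases have parametrizations $(X_n,j_n)$ on $[0,1]$ that converge uniformly to some $(X,j)$. This limit is Lipschitz with a constant depending only on $R,\Lambda,\alpha$, and $X'\in\R_+e(j)$ a.e.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$. Cut $\Gamma_n$ into at most $\Lambda/\eta_0+1$ arcs, on each of which the phase stays in an interval $I$ of length $\eta_0$. Cut each arc further, whenever the distance from the previous cut or the variation of the phase since that cut reaches $\delta$. At most $\Lambda/\delta$ pieces end for the second reason. Consider on a given arc the projection onto the axis of $\mathcal C(I)$. By Lemma \ref{L.4.2}, for large $n$ it increases by at least $\frac\delta2$ along each piece that ends for the first reason, and it decreases by at most $\delta$ along any other piece. So there are at most $C/\delta$ pieces in total, with $C=C(R,\Lambda,\alpha)$.

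Now take $\delta=\delta_n\to0$ slowly, give all pieces parameter intervals of equal length, and normalize $j_n(0)\in[0,2\pi)$. The oscillation of $(X_n,j_n)$ over a parameter interval of length $h$ is then at most $C(h+\delta_n)$, which yields the convergence and the Lipschitz bound. By Lemma \ref{L.4.2}, the increment of $X$ over a short parameter interval lies in $\mathcal C(I)$ whenever $j$ stays in the interior of $I$ there. This gives $X'\in\R_+e(j)$.
\end{proof}

We can now compare the evolutions of one curve in two regular sequences. Let $N_r(\Sigma)$ be the closed $r$-neighborhood of $\Sigma$. We say that a Jordan curve $\Gamma$ is {\it $r$-close} to a Jordan curve $\Sigma$ if $\Gamma\subseteq N_r(\Sigma)$ and the regions bounded by the two curves agree outside $N_r(\Sigma)$.

\begin{proposition}\label{P.4.4}
Let $\Sigma$ be a $C^1$ Jordan curve and let $r>0$ be small enough. (If $\Sigma$ is a circle, a fixed small multiple of its radius will do.) Let $T:=r^2/20$ and $\delta\in(0,\frac r{10})$. To each regular sequence one can assign smooth closed curves $\Gamma_n(t)=\partial A_n(t)$, defined for $t\in[0,T]$ and all large $n$ and solving \eqref{2.1} in the $n$-th medium, so that the following hold.

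(i) $\Gamma_n(0)$ is $\delta$-close to $\Sigma$, and $\Gamma_n(t)$ is $r$-close to $\Sigma$.

(ii) For any $t$, a subsequence of $\Gamma_n(t)$ converges in Hausdorff distance to a set of measure zero.

(iii) If $\tilde\Gamma_n=\partial\tilde A_n$ is assigned to another regular sequence and $t_n-\tilde t_n\to0$, then both the area $|A_n(t_n)\triangle\tilde A_n(\tilde t_n)|$ and the Hausdorff distance of $\Gamma_n(t_n)$ and $\tilde\Gamma_n(\tilde t_n)$ tend to $0$.
\end{proposition}

\begin{proof}
By Whitney's theorem, the arclength parameter of $\Sigma$ extends to a circle-valued $C^1$ function $p$ on an annular neighborhood of $\Sigma$, with $\nabla p$ equal to the unit tangent on $\Sigma$. Let $\vartheta:=\arg\nabla p$. We take $r$ so small that for each $z\in\Sigma$, the ball $B_{100r}(z)$ lies in this neighborhood and meets $\Sigma$ in a single arc, and in this ball $\nabla p\neq0$ and $|\vartheta-\vartheta(z)|<\frac1{100}$. Let $N:=N_r(\Sigma)$. Differences between $\alpha(j)$ and $\vartheta$ are understood mod $2\pi$.
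\smallskip

{\it Step 1: Initial curves.} Fix a simple polygon $P$ that is a fine approximation of $\Sigma$. We require that it is $\frac\delta2$-close to $\Sigma$, that the direction of each side is within $\frac1{50}$ of $\vartheta$ along that side, and that consecutive sides are not parallel. The same $P$ is used for all regular sequences. Write the successive side directions as $\alpha(J_k)$, with $0<|\alpha(J_{k+1})-\alpha(J_k)|<\pi$. Then $0<|J_{k+1}-J_k|<\pi$ by \eqref{4.1}.

Extend each side slightly at both ends. By Lemma \ref{L.4.2}, there are $J_k$-arcs that converge uniformly, after reparametrization, to the $k$-th extended side. For large $n$, non-consecutive arcs are disjoint. Consecutive arcs meet only near the common vertex, and their algebraic intersection number is $\pm1$. By the crossing rule all their intersections have the same sign, so they meet exactly once. We thus obtain a piecewise smooth Jordan curve.

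Round each of its corners on a scale so small that the phase goes from $J_k$ to $J_{k+1}$ with total variation at most $|J_{k+1}-J_k|+\frac1n$. The resulting curves $\Gamma_n(0)$ converge to $P$, their phases have total variation at most some $\Lambda=\Lambda(P)$, and for large $n$
\begin{equation}\label{4.2}
|\alpha(j)-\vartheta|<\tfrac1{20}\qquad\text{on }\Gamma_n(0).
\end{equation}
Let $\Gamma_n(t)$ be the solutions from (A). By \eqref{2.4}, the bound $\Lambda$ holds at all times. Let $T_n\le T$ be the largest time up to which $\Gamma_n(t)\subseteq N$. Until then the curve is $r$-close to $\Sigma$, so it cannot shrink to a point, and the solution exists beyond $T_n$.
\smallskip

{\it Step 2: Transversality.} Let $z\in\Sigma$, and let $\sigma\subseteq B_{50r}(z)$ be a $J$-arc such that $\alpha(J)-\vartheta(z)\in[\frac\pi9,\frac{8\pi}9]$ mod $\pi$. Assume that its endpoints lie outside $N$, on opposite sides of $\Sigma$. We claim that
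\begin{equation}\label{4.3}
\text{$\sigma$ meets $\Gamma_n(t)$ exactly once, and transversally, for all $t\le T_n$.}
\end{equation}
Indeed, \eqref{4.1}, \eqref{4.2}, and the crossing rule show that all intersections of $\sigma$ with $\Gamma_n(0)$ are transversal and have the same sign. As $\Gamma_n(0)$ is a Jordan curve, there is only one. The endpoints of $\sigma$ stay on opposite sides of $\Gamma_n(t)$ until slightly after $T_n$, so the number of intersections cannot drop. Now \eqref{4.3} follows from (B).

Let $X\in\Gamma_n(t)$ with $t\le T_n$, and let $\alpha(J)-\vartheta(X)\in[\frac\pi8,\frac{7\pi}8]$ mod $\pi$. By Lemma \ref{L.4.2}, the maximal $J$-arc through $X$ in $B_{20r}(X)$ is close to a diameter when $n$ is large, uniformly in $X$, $t$, and $J$. So \eqref{4.3} applies to it. This has two consequences.

First, $\alpha(j)-\vartheta$ never equals $\pm\frac\pi8$ on $\Gamma_n(t)$, since at such a point the $j$-arc would be tangent to $\Gamma_n(t)$. By continuity and \eqref{4.2},
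\begin{equation}\label{4.4}
|\alpha(j)-\vartheta|<\tfrac\pi8\qquad\text{on $\Gamma_n(t)$, for $t\le T_n$.}
\end{equation}

Second, consider two such arcs through $X$, with $\alpha(J)-\vartheta(X)$ equal to $\frac\pi4$ and $\frac{3\pi}4$. They cross only at $X$, and they divide $B_{20r}(X)$ into four sectors. By \eqref{4.1} and \eqref{4.4}, $\Gamma_n(t)$ leaves $X$ through the two sectors that face the directions $\pm e^{i\vartheta(X)}$. The boundaries of the other two sectors consist of parts of the two arcs and of circular arcs outside $N$. The connected set $\Gamma_n(t)\setminus\{X\}$ misses these boundaries, so it misses these two sectors. Hence there are $\delta_n\to0$, independent of $X$ and $t$, such that in coordinates $(x,y)$ with origin $X$ and $x$-axis $e^{i\vartheta(X)}$,
\begin{equation}\label{4.5}
B_{20r}\cap\{y>|x|+\delta_n\}\subseteq A_n(t),\qquad B_{20r}\cap\{y<-|x|-\delta_n\}\subseteq\R^2\setminus A_n(t).
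\end{equation}

{\it Step 3: $T_n=T$ for large $n$.} Otherwise some $X\in\Gamma_n(T_n)$ has distance $r$ from $\Sigma$. Assume that $X$ lies outside $\Sigma$, the other case being symmetric. Let $z\in\Sigma$ be a nearest point, and use coordinates with origin $z$ and $x$-axis $e^{i\vartheta(z)}$. Then $X=(0,-r)$.

Pick $J$ with $\alpha(J)=\vartheta(z)+\frac\pi2$. By Lemma \ref{L.4.2}, there are two $J$-arcs that cross the strip $|y|\le3r$ within distance $o(1)$ of the lines $x=\pm\frac r4$. Let $Q$ be the part of the strip between them. By \eqref{4.3}, $\Gamma_n(t)\cap Q$ is a single arc for each $t\le T_n$. By \eqref{4.4}, the phases at its two ends differ by less than $\pi$. Since $V=\partial_sj$, we get
\[
\Big|\frac d{dt}|A_n(t)\cap Q|\Big|<\pi.
\]
We have $A_n(0)\cap Q\subseteq\{y>-\frac r5\}$, while \eqref{4.5} gives $A_n(T_n)\supseteq Q\cap\{y>-\frac{7r}{10}\}$. So this area has grown by at least $\frac{r^2}5$, and $T_n\ge\frac{r^2}{5\pi}>T$, a contradiction. This proves (i), and (ii) follows from Lemma \ref{L.4.3}.
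\smallskip

{\it Step 4: An inequality for limit curves.} Fix $t\in[0,T]$. Let $(X,j)$ and $(\tilde X,\tilde j)$ be subsequential limits of $\Gamma_n(t)$ and $\tilde\Gamma_n(t)$ from Lemma \ref{L.4.3}. By \eqref{4.4}, $p$ increases along $X$ whenever $X$ moves, and it makes exactly one turn. So $X$ traces a Jordan curve, which is locally a Lipschitz graph and bounds a region $A$. Convergence of winding numbers gives $|A_n(t)\triangle A|\to0$ along the subsequence. The same holds for $\tilde X$, with a region $\tilde A$. If $|h|<r$, then $p$ also increases along $\tilde X+h$, because $|\alpha(\tilde j)-\vartheta(\tilde X+h)|<\frac\pi4$. We claim that
\begin{equation}\label{4.6}
\int_0^1\chi_{\tilde A+h}(X)\,dj+\int_0^1\chi_A(\tilde X+h)\,d\tilde j\le2\pi\qquad\text{for a.e. }h\in B_r.
\end{equation}

Apply the area formula to the Lipschitz map $(\sigma,\tilde\sigma)\mapsto X(\sigma)-\tilde X(\tilde\sigma)$. It shows that for a.e.\ $h$, the curves $X$ and $\tilde X+h$ meet at finitely many parameter pairs, and at each of them they have non-zero, non-parallel derivatives with directions $e(j)$ and $e(\tilde j)$. If they do not meet, then one lies inside the other and the left-hand side of \eqref{4.6} equals $2\pi$.

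Otherwise the crossings occur in the same cyclic order on both curves, namely the order given by $p$. At each crossing one curve enters the region bounded by the other, while the other leaves the region bounded by the first. So the arcs that contribute to \eqref{4.6} alternate between the two curves, and they form a loop along which $p$ makes one turn. A continuous lift of $\vartheta$ gains $2\pi$ along this loop. On each arc, choose the lift of the phase whose image under $\alpha$ is within $\frac\pi4$ of this lift of $\vartheta$. The phase then also gains $2\pi$ along the loop, if we count its jumps at the junctions. At each junction the outgoing arc crosses the incoming curve from right to left, so the jump is positive by \eqref{4.1}. The left-hand side of \eqref{4.6} is $2\pi$ minus the sum of the jumps, which proves the claim.
\smallskip

{\it Step 5: Proof of (iii).} Let $\rho\in(0,r)$, let $\zeta$ be a smooth probability density supported in $B_\rho$, and set
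\[
M_n(t):=\int\zeta(h)\,\big|A_n(t)\cap(\tilde A_n(t)+h)\big|\,dh.
\]
Define $F_n(x):=\int\zeta(h)\chi_{A_n(t)}(x+h)\,dh$ and $\tilde F_n(x):=\int\zeta(h)\chi_{\tilde A_n(t)+h}(x)\,dh$. Then \eqref{2.3} gives
\[
-M_n'(t)=\int_{\Gamma_n(t)}\tilde F_n\,dj_n+\int_{\tilde\Gamma_n(t)}F_n\,d\tilde j_n,\qquad\text{so }|M_n'|\le2\Lambda.
\]
Along any subsequence as in Step 4, both integrands converge uniformly, and the phases converge uniformly with bounded variation. So the right-hand side converges to the $\zeta$-average of the left-hand side of \eqref{4.6}. Hence $\limsup_n(-M_n'(t))\le2\pi$ for every $t$. By dominated convergence and \eqref{2.3}, the function $D_n:=|A_n|+|\tilde A_n|-2M_n$ satisfies
\[
\sup_{t\le T}\big(D_n(t)-D_n(0)\big)\le2\int_0^T(-M_n'-2\pi)_+\,dt\to0.
\]
Now $D_n(t)$ differs from $|A_n(t)\triangle\tilde A_n(t)|$ by at most $2|N_\rho(\tilde\Gamma_n(t))|$. By Lemma \ref{L.4.3}, this is at most $C\rho+o(1)$ uniformly in $t$, with $C$ independent of $\rho$. Since both initial curves converge to $P$ and $\rho$ is arbitrary,
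\[
\sup_{t\le T}|A_n(t)\triangle\tilde A_n(t)|\to0.
\]
We also have $|A_n(t)\triangle A_n(t')|\le\Lambda|t-t'|$ by \eqref{2.4}, so the first claim in (iii) follows.

Finally, let $s\in(0,r)$ and $X\in\Gamma_n(t_n)$. For large $n$, \eqref{4.5} shows that $B_{2s}(X)$ contains one disc of radius $\frac s2$ inside $A_n(t_n)$ and another one outside it. If $B_{2s}(X)$ missed $\tilde\Gamma_n(\tilde t_n)$, one of these discs would lie in the symmetric difference, which is impossible for large $n$. Exchanging the two sequences finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{T.1.3}}\label{S5}

We first extend the comparison to all initial data and all times.

\begin{theorem}\label{T.5.1}
Let $u_n$ and $\tilde u_n$ solve \eqref{2.2} in two regular sequences of media with the same $\alpha\in\mathcal A$. Assume that they have a common continuous initial datum $u_0$ that is constant outside a compact set. Then $u_n-\tilde u_n\to0$ uniformly on $[0,T_0]\times\R^2$ for each $T_0>0$.
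\end{theorem}

\begin{proof}
Proposition \ref{P.4.4}(i) for a very large circle, together with (C), shows the following. For large $n$, the functions $u_n$ and $\tilde u_n$ are equal to the constant value of $u_0$ outside a fixed disc, at all times up to $T_0+1$.

Fix $a<b$. Let $E$ be the set of all limit points of sequences $(t_n,x_n)$ with $u_n(t_n,x_n)\ge b$. Define $F$ in the same way, using $\tilde u_n(t_n,x_n)\le a$, and let $E_t,F_t$ be the time slices. It suffices to show that $E_t\cap F_t=\emptyset$ for $t\le T_0$, since $a<b$ are arbitrary and the two sequences can be exchanged. We may assume that $\{u_0\ge b\}$ and $\{u_0\le a\}$ are non-empty, and we let $d_0>0$ be their distance. We will prove that
\begin{equation}\label{5.1}
\dist(E_t,F_t)\ge d_0\qquad\text{for }t\le T_0.
\end{equation}
One of the families $E_t$, $F_t$ is uniformly bounded. We assume that it is $E_t$, as the other case is symmetric.

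Proposition \ref{P.4.4}(i) for circles and (C) give $c>0$ with the following property. If $E_t$ misses $\overline{B_\rho(x)}$, then $E$ misses $(t,t+c\rho^2)\times B_{\rho/4}(x)$. Therefore $\dist(x,E_t)\to0$ as $t\uparrow t_*$ whenever $x\in E_{t_*}$. The same barriers started at time $0$ give $E_0\subseteq\{u_0\ge b\}$. The analogous claims hold for $F$. So \eqref{5.1} holds at $t=0$, and it holds at $t_*$ if it holds on $[0,t_*)$. It remains to show that if it holds at $t_*$, then it also holds for slightly larger times.

If $E_{t_*}$ is empty, then $u_n(t_*,\cdot)<b$ for large $n$, and this persists. Otherwise apply (D) to $E_{t_*}$ and $F_{t_*}$. We obtain a set $U$ whose boundary has distance at least $\frac{d_0}2$ from both. Choose $r$ so that Proposition \ref{P.4.4} applies to each of the finitely many components of $\partial U$, and so that their $r$-neighborhoods are disjoint. Let $T:=r^2/20$.

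Suppose that $x\in E_{t_*+\tau}$ and $y\in F_{t_*+\tau}$ satisfy $|x-y|<d_0$, for some $\tau\in(0,T)$. After passing to subsequences of the two sequences of media and relabeling them, we have $(\tau_n,x_n)\to(\tau,x)$ and $(\tilde\tau_n,y_n)\to(\tau,y)$ such that
\[
u_n(t_*+\tau_n,x_n)\ge b\qquad\text{and}\qquad\tilde u_n(t_*+\tilde\tau_n,y_n)\le a.
\]
Fix $\delta\in(0,\frac r{10})$ with $|x-y|<d_0-6\delta$. For any regular sequence, Proposition \ref{P.4.4} with this $\delta$ provides an evolving curve for each component of $\partial U$. The points enclosed by an odd number of these curves form an evolving open set. At time $0$ it agrees with $U$ outside $N_\delta(\partial U)$.

Consider first the sequence of media of $u_n$. Along a subsequence, the union of its curves at time $\tau$ converges to a compact set $Z$ of measure zero. Choose $w\notin Z$ within distance $\delta$ of $\frac12(x+y)$. Then $h:=x-w$ and $\tilde h:=y-w$ both have length less than $\frac{d_0}2-2\delta$.

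The functions $u_n(t_*+\cdot,\cdot+h)$ and $\tilde u_n(t_*+\cdot,\cdot+\tilde h)$ solve \eqref{2.2} in translated media, which again form regular sequences. Let $U_n(t)$ and $\tilde U_n(t)$ be the evolving sets assigned to these two sequences. By the definition of $E$ and $F$ and the bounds on $h$ and $\tilde h$, for large $n$ we have
\[
\{u_n(t_*,\cdot+h)\ge b\}\subseteq U_n(0)\qquad\text{and}\qquad\{\tilde u_n(t_*,\cdot+\tilde h)\le a\}\cap\overline{\tilde U_n(0)}=\emptyset.
\]
Hence (C) gives $x_n-h\in U_n(\tau_n)$ and $y_n-\tilde h\notin\tilde U_n(\tilde\tau_n)$, and both of these points converge to $w$. By Proposition \ref{P.4.4}(iii), $\partial U_n(\tau_n)$ and $\partial\tilde U_n(\tilde\tau_n)$ both converge to $Z$. So for large $n$ a fixed disc around $w$ misses both boundaries, and it must then lie in $U_n(\tau_n)\setminus\tilde U_n(\tilde\tau_n)$. This contradicts the first claim in Proposition \ref{P.4.4}(iii), and \eqref{5.1} is proved.
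\end{proof}

\begin{proof}[Proof of Theorem \ref{T.1.3}]
Let $\psi$ be a directed mixing stream function with direction function $\alpha$, and define
\[
w(J):=\int_0^Je^{i\alpha(J')}\,dJ'-\frac12\int_0^\pi e^{i\alpha(J')}\,dJ'.
\]
Since $\alpha\in\mathcal A$, we have $w(J+\pi)=-w(J)$, and $w$ is the arclength parametrization of a closed convex $C^1$ curve of length $2\pi$. Let $W$ be the convex body that it bounds. The longest segment in $\partial W$ has length $\ell(\alpha)$. We will show that $\psi$ homogenizes with Wulff shape $W$.

By the Borel--Cantelli lemma, for almost all $\omega$ the event in Definition \ref{D.3.1} holds for each rational $J$ and all large integers $L$. Fix such an $\omega$ and any sequence $\eps_n\to0$. The $J$-arcs of $\psi(\eps_n^{-1}\cdot,\omega)$ are those of $\psi(\cdot,\omega)$ scaled by $\eps_n$. So the media $({\rm id},\psi(\eps_n^{-1}\cdot,\omega))$ form a regular sequence, and the corresponding solutions to \eqref{2.2} are $u^{\eps_n}(\cdot,\cdot,\omega)$.

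Next, mollify $\alpha$ and take a convex combination with the identity to obtain smooth $\alpha_n\in\mathcal A$ with $\alpha_n'>0$ that converge uniformly to $\alpha$. In the medium $(\alpha_n^{-1},0)$, the $J$-arcs are segments with direction $e^{i\alpha_n(J)}$. So these media also form a regular sequence. Let $W_n$ be constructed from $\alpha_n$ as above. The radius of curvature of $\partial W_n$ at the point with tangent angle $\theta$ is $(\alpha_n^{-1})'(\theta)$, so \eqref{2.2} for this medium is \eqref{1.3} with $W_n$. Since $W_n\to W$, its solutions $\bar u_n$ converge locally uniformly to $\bar u$ by \cite{CMNP}. The convergence is uniform on $[0,T]\times\R^2$ because they are constant outside a fixed disc.

Theorem \ref{T.5.1} now gives $u^{\eps_n}-\bar u_n\to0$, and hence $u^{\eps_n}\to\bar u$, uniformly on $[0,T]\times\R^2$. The exceptional set of $\omega$ does not depend on $u_0$, $T$, or $(\eps_n)$, so $\psi$ homogenizes with Wulff shape $W$.

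Part (ii) now follows from Theorem \ref{T.3.4}. So does the first claim in (i), since then $\lambda_*=\infty$ (a constant $\psi$ is trivially directed). If the law of $\psi$ is invariant under all rotations, then Theorem \ref{T.3.4} gives $\alpha(J)=\alpha(0)+J$, and $W$ is the unit disc.
\end{proof}

\end{document}
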